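\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{MainTheorem}{Theorem}

\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\J{\mathcal{J}}
\def\II{\mathrm{II}}
\def\spin{\mathrm{Spin}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator*{\mean}{mean}

\title{Hadwiger-type theorems for Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hadwiger's theorem is extended from convex bodies to Riemannian manifolds: an isometry invariant valuation on compact Riemannian $n$-manifolds with boundary which is Lipschitz in the metric is a linear combination of the $n+1$ intrinsic volumes. Moreover, the locally determined measures on convex domains which are weakly continuous under noncollapsed Gromov--Hausdorff convergence with curvature bounded below are classified. They form a space of dimension $\lfloor (n+2)^2/4\rfloor$, spanned by the Riemannian curvature measures of Fu and Wannerer. Neither result assumes differentiability or a formula in terms of the curvature.
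\end{abstract}

\maketitle

\section{Introduction}

A real valued functional $\mu$ on a class of sets is called a {\bf valuation} if $\mu(\emptyset)=0$ and
\begin{equation}\label{eq_val}
\mu(P_1\cup P_2)+\mu(P_1\cap P_2)=\mu(P_1)+\mu(P_2)
\end{equation}
whenever all four sets belong to the class. By Hadwiger's theorem \cite{hadwiger}, the continuous and rigid motion invariant valuations on convex bodies in $\R^n$ are spanned by the intrinsic volumes $V_0,\ldots,V_n$. Schneider \cite{schneider} proved a local version, which characterizes Federer's curvature measures.

Alesker \cite{alesker00} showed that the space of invariant valuations stays finite-dimensional if the rotation group is replaced by any compact group which is transitive on the unit sphere. For $\spin(9)$, the dimensions were found by Bernig and Voide \cite{bernig_voide}, and a basis and the principal kinematic formula by Kotrbat\'y and Wannerer \cite{kotrbaty_wannerer}. Recently Knoerr \cite{knoerr} proved Hadwiger's theorem in hyperbolic space.

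All these results need a large group of isometries. A generic Riemannian manifold has none, and yet it carries distinguished valuations. The oldest are the intrinsic volumes, which go back to Weyl \cite{weyl}. Bernig and Voide \cite{bernig_voide} found another one, $\mu^{\mathrm{sec}}$, whose Klain function is the sectional curvature. Fu and Wannerer \cite{fu_wannerer} placed all of them in the family of {\bf Riemannian curvature measures}. These objects are defined by formulas, and the purpose of this paper is to characterize them by axioms of Hadwiger's kind.

All metrics and boundaries are smooth, and $n\geq2$. A set of metrics on a compact manifold is called {\bf bounded} if the metrics and their inverses are bounded in $C^2$.

\begin{Definition}
A {\bf Riemannian valuation} is a real valued function $\mu$ on the isometry classes of compact Riemannian $n$-manifolds with (possibly empty) boundary which restricts to a valuation on the compact domains with smooth boundary in every Riemannian $n$-manifold. It is {\bf Lipschitz} if for every compact $P$ and every bounded set of metrics on $P$ there is a constant $C$ with
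\begin{displaymath}
|\mu(P,g)-\mu(P,g')|\leq C\|g-g'\|_{C^0}
\end{displaymath}
for all $g,g'$ in this set.
\end{Definition}

\begin{MainTheorem}\label{thm_hadwiger}
The intrinsic volumes $V_0,\ldots,V_n$ form a basis of the space of Lipschitz Riemannian valuations.
\end{MainTheorem}

Let us compare this with earlier characterizations. Lovelock \cite{lovelock} and Gilkey \cite{gilkey} start from a smooth or polynomial expression in the derivatives of the metric. Fu and Wannerer \cite{fu_wannerer} single out the Lipschitz--Killing measures within their family by invariance under isometric immersions. In Theorem \ref{thm_hadwiger} no local formula is given, and the main step is to produce one. It rests on the observation that a small piece of a manifold can be copied many times into another manifold without losing control of the curvature. Once the formula is known to be polynomial, Lovelock's theorem applies.

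The Lipschitz condition cannot be weakened to continuity, as the total mean curvature of the boundary shows (see the examples in Section \ref{sec_measures}). In the second part of the paper we determine what continuity alone allows, in the setting of Schneider's theorem.

By a {\bf pair} $(M,P)$ we mean a closed Riemannian $n$-manifold $M$ together with a compact domain $P\subset M$ with smooth boundary and second fundamental form $\II\geq0$. The case $P=M$ is allowed.

\begin{Definition}
A {\bf natural measure} $\Phi$ assigns to each pair a finite signed Borel measure $\Phi(P,\cdot)$ on $P$, in such a way that every isometry $U\to U'$ between open subsets of $M$ and $M'$ which maps $U\cap P$ onto $U'\cap P'$ preserves the measures.
\end{Definition}

Examples are given by the products of the curvature tensor $R$ and of $\II$ in the algebra of double forms (Section \ref{sec_forms}):
\begin{align*}
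\Phi_j(P,U)&:=\int_{U\cap P}\tr(R^j), && 0\leq 2j\leq n,\\
\Phi_{j,b}(P,U)&:=\int_{U\cap\partial P}\tr_{\partial P}(R^j\,\II^b), && j,b\geq0,\quad 2j+b\leq n-1.
\end{align*}
Up to normalization, these are the Riemannian curvature measures of \cite{fu_wannerer}, evaluated on smooth domains.

We use two kinds of convergence of pairs $(M_i,P_i)$ to a pair $(M,P)$ of the same dimension.
\begin{itemize}
\item The convergence is {\bf bounded} if all $M_i$ are the same manifold, and both the metrics and the boundaries (as graphs over $\partial P$) converge in $C^1$ and stay bounded in $C^2$.
\item It is convergence {\bf with curvature bounded below} if the sectional curvatures of the $M_i$ have a common lower bound and all spaces are isometrically embedded in a compact metric space in which $M_i\to M$ and $P_i\to P$ in the Hausdorff sense. We also require that inner distances in $P_i$ converge to those in $P$.
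\end{itemize}
The first kind is a very special case of the second.

\begin{MainTheorem}\label{thm_schneider}
For a natural measure $\Phi$ the following are equivalent.
\begin{enumerate}
\item $\Phi$ is a linear combination of the $\Phi_j$ and $\Phi_{j,b}$.
\item $\Phi$ is weakly continuous under convergence with curvature bounded below.
\item $\Phi$ is weakly continuous under bounded convergence.
\end{enumerate}
The space of these measures has dimension $\lfloor (n+2)^2/4\rfloor$.
\end{MainTheorem}

The total mass of $\Phi_{1,n-3}$ is a multiple of $\mu^{\mathrm{sec}}$, so Theorem \ref{thm_schneider} explains in which sense this valuation is canonical. On closed manifolds it says that the Lipschitz--Killing measures are the only natural measures which are continuous in this sense.

For $P=M$, the implication $(1)\Rightarrow(2)$ is related to conjectures of Alesker \cite{alesker18}, formulated jointly with Petrunin. The measure $\Phi_1$ was treated by Lebedeva and Petrunin \cite{lebedeva_petrunin}, who also allow singular limits. For $j\geq3$, nonnegative sectional curvature does not give $R^j$ a sign \cite{geroch}. We replace positivity by a Monge--Amp\`ere argument, modelled on Serre's compensated integrability \cite{serre}.

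Two limitations should be stated. Our limits are smooth and of full dimension, so Alesker's conjectures on singular limits and on collapse are not settled here. Also, we do not know whether continuity suffices in Theorem \ref{thm_hadwiger} if one asks for the conclusion on closed manifolds only.

\section{Double forms and curvature measures}\label{sec_forms}

On $\bigoplus_p\Lambda^p(\R^d)^*\otimes\Lambda^p(\R^d)^*$ we use the commutative product
\begin{displaymath}
(\alpha\otimes\beta)(\gamma\otimes\delta)=(\alpha\wedge\gamma)\otimes(\beta\wedge\delta).
\end{displaymath}
For a covector $\xi$ put $\hat\xi:=\xi\otimes\xi$, and let $\A^p$ be the span of the products $\hat\xi_1\cdots\hat\xi_p$. Thus $\A^1$ is the space of symmetric bilinear forms and $\A^2$ is the space of algebraic curvature tensors. The Euclidean metric is denoted by $e\in\A^1$.

For $\Theta\in\A^p$ and a simple $p$-vector $X$ we write $\Theta(X):=\Theta(X,X)$. If all these values vanish, then $\Theta$ is orthogonal to $\A^p$ and hence zero. Identifying a $p$-plane with a unit simple $p$-vector, we get
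\begin{equation}\label{eq_norm}
|\Theta|\leq C\int_{\Gr_p}|\Theta(X)|\,dX.
\end{equation}
The {\bf trace} of $\Theta$ is the sum of its values on the coordinate $p$-planes of an orthonormal basis. Hence
\begin{equation}\label{eq_gram}
\tr(\hat\xi_1\cdots\hat\xi_p)=\det\big(\langle\xi_a,\xi_b\rangle\big),\qquad \tr\Theta=\frac{\Theta\, e^{d-p}}{(d-p)!},
\end{equation}
where forms of top degree are identified with numbers. On a hypersurface, forms are restricted to the tangent space before the trace is taken.

We write $\Theta\geq0$ if $\Theta(X)\geq0$ for all simple $X$. Since $(\Theta\hat\xi)(X)=\Theta(\iota_\xi X)$, this property is preserved under multiplication by positive semidefinite elements of $\A^1$. For $\Theta'\geq0$, the notation $\Theta\prec\Theta'$ means that $-C\Theta'\leq\Theta\leq C\Theta'$. Writing a form $B\prec Y$ in $\A^1$ as a difference of two semidefinite forms bounded by multiples of $Y$, we see that $B_1,B_2\prec Y$ implies $B_1B_2\prec Y^2$.

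The curvature tensor is normalized so that its value on a plane is the sectional curvature. The Gauss equation then reads $R^{\partial P}=R+\frac12\II^2$. Denoting total masses by $\Phi_j(P)$ and $\Phi_{j,b}(P)$, the {\bf intrinsic volumes} of a compact manifold with boundary are
\begin{displaymath}
V_{n-m}(P)=(2\pi)^{-m/2}\bigg(\frac{\Phi_{m/2}(P)}{(m/2)!}+\sum_{2j+b=m-1}\frac{\Phi_{j,b}(P)}{j!\,b!}\int_0^\infty t^be^{-t^2/2}dt\bigg),
\end{displaymath}
where the first term is omitted for odd $m$. They are valuations, $V_0=\chi$, and $V_{n-m}(\partial P)=2V_{n-m}(P)$ for odd $m$. We will use two known facts about their variation.

\begin{Proposition}[\cite{myers,gps}]\label{prop_variation}
The first variation of $V_k(P,g)$ in the direction $h$ has the form
\begin{displaymath}
\int_P\langle E_k,h\rangle+\int_{\partial P}\langle F_k,h|_{T\partial P}\rangle,
\end{displaymath}
where $E_k$ and $F_k$ are universal polynomials in $R$ and in $R,\II$ respectively.
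\end{Proposition}

\begin{Proposition}[\cite{lovelock}]\label{prop_lovelock}
A natural symmetric $2$-tensor on Riemannian $n$-manifolds which is a smooth function of the $2$-jet of the metric and is divergence free for every metric is a linear combination of the $E_k$ with $k\geq1$ and $n-k$ even.
\end{Proposition}

On an open subset of $\R^d$, let $D^2u$ be the Euclidean Hessian of a function $u$. For a field $h$ of symmetric bilinear forms put
\begin{displaymath}
L(h):=-\frac12\sum_{a,b}(dy^a\otimes dy^b)\,\partial_a\partial_bh\in\A^2 .
\end{displaymath}
If $g$ is a metric with Christoffel symbols $\Gamma^a=-\Hess y^a\in\A^1$, then
\begin{equation}\label{eq_curv}
R=L(g)-\frac12\sum_{a,b}g_{ab}\Gamma^a\Gamma^b,\qquad L(du\otimes du)=\frac12(D^2u)^2 .
\end{equation}
The first identity is the usual coordinate formula for $R$, and the second is a direct computation.

The forms $L(h)$, $D^2u$ and $e$ are closed in each of the two tensor factors. If $\Theta$ is a product of such forms of the appropriate degree and $\psi$ has compact support, two integrations by parts give
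\begin{equation}\label{eq_parts}
\int\psi\,L(h)\,\Theta=-\frac12\int h\,D^2\psi\,\Theta,\qquad \int\psi\,D^2u\,\Theta=\int u\,D^2\psi\,\Theta .
\end{equation}

\section{Weakly continuous functions of the curvature}\label{sec_weak}

We treat two cases at once. In the {\bf interior case}, $d=n$, $N=M$ and $\J=\A^2(\R^n)$. In the {\bf boundary case}, $d=n-1$, $N=\partial P$, and $\J$ is the product of $\A^2(\R^n)$ with the cone of positive definite forms on $\R^{n-1}$. Let $\sigma$ be the Riemannian measure of $N$, and let $\xi'$ be the projection of $\xi\in\R^n$ to $\R^d$.

Given $x\in N$ and an orthonormal frame at $x$, the {\bf jet} $J$ at $x$ is $R_x$ or $(R_x,\II_x)$ respectively. In the boundary case the last vector of the frame is the outer normal. In the associated normal coordinates we have
\begin{displaymath}
g=e+O(|y|^2),\qquad P=\{y^n+\rho(y')\leq0\},\qquad \rho=O(|y'|^2),
\end{displaymath}
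and the second derivatives of $g$ and $\rho$ at $0$ are linear functions of $J$.

Every $J\in\J$ is the jet of some pair. Indeed, take a suitable ellipsoid in a large flat torus, and add to the metric a quadratic polynomial which is cut off in a tiny ball. This change is small in $C^1$, so it preserves $\II>0$.

A continuous function $f$ on $\J$ is called {\bf weakly continuous} if $f(J_i)\sigma_i\to f(J)\sigma$ weakly under bounded convergence. This is meant locally, on sets where the jets stay in a compact subset of $\J$, and with respect to uniformly convergent frames. The next proof uses the resonance method of compensated compactness \cite{tartar,bco}.

\begin{Proposition}\label{prop_null}
A weakly continuous function $f$ is a polynomial. If it is also $\mathrm O(d)$-invariant, it is a linear combination of the functions $\tr(R^j)$ in the interior case, and of the functions $\tr_{\R^{n-1}}(R^j\II^b)$ in the boundary case.
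\end{Proposition}

\proof
We call $\Lambda$ a \emph{wave of frequency $\xi$} if $\Lambda=(\hat\xi\hat\eta,0)$ with $\xi,\eta\in\R^n$, or if $\Lambda=(0,\hat\xi)$ with $\xi\in\R^{n-1}$. The second type occurs only in the boundary case. The waves span the vector space containing $\J$.

\emph{Step 1.} Let $\Lambda_l$ be finitely many waves with frequencies $\xi_l$. We claim that
\begin{equation}\label{eq_mean}
f(J)=\mean_{z\in\R^d}f\Big(J+\sum_lt_l\cos\langle\xi_l',z\rangle\,\Lambda_l\Big)
\end{equation}
whenever $J+\sum_l[-1,1]\,t_l\Lambda_l\subset\J$.

Take a pair with jet $J$ at the origin of normal coordinates, and a function $0\leq\psi\leq1$ with small support and $\psi(0)=1$. Put $\theta_l=\langle\xi_l,y\rangle$ in the interior case and $\theta_l=\langle\xi_l,(y',y^n+\rho(y'))\rangle$ in the boundary case. For each wave of the first type add $2\varepsilon^2t_l\psi\cos(\theta_l/\varepsilon)\hat\eta_l$ to $g$. For each wave of the second type subtract $\varepsilon^2t_l\psi(y',0)\cos(\langle\xi_l,y'\rangle/\varepsilon)$ from $\rho$.

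Along the perturbed $N$ we have $\theta_l=\langle\xi_l',y'\rangle+O(\varepsilon^2)$. By \eqref{eq_curv}, the perturbed jet is
\begin{displaymath}
J(y')+\psi\sum_lt_l\cos(\langle\xi_l',y'\rangle/\varepsilon)\,\Lambda_l(y')+o(1),
\end{displaymath}
with continuous $\Lambda_l(\cdot)$ and $\Lambda_l(0)=\Lambda_l$. In particular, $\II$ stays positive on the support of $\psi$, and we obtain pairs which converge boundedly as $\varepsilon\to0$. The weak limit of the values of $f$ is the mean over the fast variable. This is a continuous function of $y'$, and evaluating it at $0$ gives \eqref{eq_mean}.

\emph{Step 2.} The identity \eqref{eq_mean} is inherited by mollifications of $f$, for small $t_l$. For smooth $f$, differentiating it twice with a single wave gives $D^2f[\Lambda,\Lambda]=0$. So the mollifications are affine in each direction of a basis consisting of waves, and hence are polynomials of bounded degree. Therefore $f$ is a polynomial.

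Differentiating \eqref{eq_mean} once in each $t_l$ now gives
\begin{equation}\label{eq_resonance}
D^kf[\Lambda_1,\ldots,\Lambda_k]\equiv0\qquad\text{if }\ \xi_1'+\cdots+\xi_k'=0,
\end{equation}
because the mean of $\prod_l\cos\langle\xi_l',z\rangle$ is then positive.

\emph{Step 3.} Let $f$ be invariant, fix $j$ and $b$, and put
\begin{displaymath}
p(\xi_1,\eta_1,\ldots,\xi_j,\eta_j,\zeta_1,\ldots,\zeta_b):=D^{j+b}f(0)\big[(\hat\xi_1\hat\eta_1,0),\ldots,(\hat\xi_j\hat\eta_j,0),(0,\hat\zeta_1),\ldots,(0,\hat\zeta_b)\big].
\end{displaymath}
This polynomial is $\mathrm O(d)$-invariant and quadratic in each of its $2j+b$ arguments.

Suppose that the projections of the arguments to $\R^d$ satisfy a nontrivial relation $\sum_l(a_l\xi_l'+b_l\eta_l')+\sum_mc_m\zeta_m=0$. The form $\hat\xi_l\hat\eta_l$ depends only on $\xi_l\wedge\eta_l$. So if $(a_l,b_l)\neq0$, it is also a wave of frequency $a_l\xi_l+b_l\eta_l$. Likewise, if $c_m\neq0$, then $\hat\zeta_m$ is a multiple of a wave of frequency $c_m\zeta_m$. We apply \eqref{eq_resonance} to these waves and differentiate in the remaining directions. It follows that $p$ vanishes whenever the projections are linearly dependent.

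Thus $p=0$ if $2j+b>d$. Otherwise, by the first fundamental theorem for $\mathrm O(d)$, $p$ is a polynomial in the Gram matrix $G$ of the projections and in the normal components. The singular semidefinite matrices are Zariski dense in the irreducible hypersurface $\det G=0$, so $\det G$ divides $p$. Since $\det G$ is already quadratic in each argument, $p$ is a constant multiple of it. By \eqref{eq_gram}, the part of $f$ of bidegree $(j,b)$ is a multiple of $\tr_{\R^d}(R^j\II^b)$.
\endproof

\section{Lipschitz valuations}\label{sec_lipschitz}

Let $\mu$ be a Riemannian valuation. We first note that it is {\bf local} in the following sense: if two metrics $g,g'$ on $P$ agree outside a compact subset $K$ of an open set $U\subset P$, then $\mu(P,g')-\mu(P,g)$ depends only on $(U,g|_U,g'|_U)$.

To see this, choose $u:P\to[0,1]$ which vanishes near $K$, equals $1$ outside a compact subset of $U$, and is such that $\frac13$ and $\frac23$ are regular values of $u$ and of $u|_{\partial P}$. Let $P_1$ and $P_2$ be the sets $\{u\leq\frac23\}$ and $\{u\geq\frac13\}$ with their corners rounded off. Then $P_1\cup P_2=P$, the intersection $P_1\cap P_2$ has smooth boundary, and $g=g'$ on $P_2$. By \eqref{eq_val} the difference in question equals $\mu(P_1,g')-\mu(P_1,g)$, and $P_1\subset U$.

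In particular, the effects of changes with disjoint supports add up. The main step is the following proposition, which is valid for $n\geq1$.

\begin{Proposition}\label{prop_closed}
Let $\mu$ be a local and Lipschitz function on the isometry classes of closed Riemannian $n$-manifolds. Then there are constants $c_k$, where $k\geq1$ and $n-k$ is even, such that for every closed $M$ the number $\mu(M,g)-\sum_kc_kV_k(M,g)$ is independent of $g$.
\end{Proposition}

Until the end of its proof, $\mu$ is such a function. Constants depend only on $\mu$ and on the bounds which make the metrics involved a bounded set.

\begin{Lemma}\label{lem_copy}
Let $g,g'$ belong to a bounded set of metrics and let $r>0$ be small.
\begin{enumerate}
\item If $g=g'$ outside a ball of radius $r$, then $|\mu(g)-\mu(g')|\leq Cr^n\|g-g'\|_{C^0}$.
\item If $\|g-g'\|_{C^0}\leq r^2$, then $|\mu(g)-\mu(g')|\leq C\int_M\sup_{B(x,r)}|g-g'|\,dx$.
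\end{enumerate}
\end{Lemma}

\proof
(1) After a quadratic change of coordinates with bounded coefficients, $g-e$ vanishes to first order at the center of the ball. Let $\psi$ be a cutoff function at scale $r$ which equals $1$ near the ball. Then $e+\psi(g-e)$ and $e+\psi(g-e)+(g'-g)$ are bounded in $C^2$, and are Euclidean outside a ball of radius $Cr$.

Insert $m\geq cr^{-n}$ disjoint copies of the first metric into a fixed flat torus, and then do the same with the second. The two resulting metrics lie in a bounded set, and their distance is at most $C\|g-g'\|_{C^0}$. By locality, the values of $\mu$ on them differ by $m(\mu(g')-\mu(g))$. The Lipschitz property gives the claim.

(2) Take a partition of unity $(\psi_l)$ subordinate to balls of radius $r/4$ with bounded overlap, whose first and second derivatives are $O(r^{-1})$ and $O(r^{-2})$. By interpolation, $\|g-g'\|_{C^1}\leq Cr$. Hence the metrics $g+\sum_{l\leq m}\psi_l(g'-g)$ lie in a bounded set. Apply (1) to consecutive ones and sum.
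\endproof

\begin{Lemma}\label{lem_derivative}
There is a continuous $\mathrm O(n)$-equivariant map $E:\A^2\to\A^1$ such that
\begin{equation}\label{eq_derivative}
\mu(g+h)-\mu(g)=\int_0^1\!\!\int_M\langle E(R_{g+th}),h\rangle\,d\vol_{g+th}\,dt
\end{equation}
whenever $g$ and $g+h$ are metrics and $h$ is supported in a coordinate ball.
\end{Lemma}

\proof
\emph{Step 1.} Let $Q=(-\frac12,\frac12)^n$. For small $\delta>0$ choose $\psi_\delta:\R^n\to[0,1]$ which is supported in $Q$, equals $1$ on $(1-\delta)Q$, and satisfies $|D^l\psi_\delta|\leq C\delta^{-l}$ for $l=1,2$. For $R\in\A^2$ let $g_R$ be a metric on a torus which near the origin is the second order Taylor polynomial, in normal coordinates, of a metric with curvature $R$. For $h\in\A^1$ and small $\varepsilon$ put
\begin{displaymath}
q^\delta_\varepsilon(R,h):=\frac{\mu\big(g_R+\varepsilon\psi_\delta(y/r)h\big)-\mu(g_R)}{\varepsilon r^n},\qquad r:=\frac{\sqrt\varepsilon}{\delta}.
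\end{displaymath}

Let $(R,h)$ range over a bounded set. By the choice of $r$, the perturbation is bounded in $C^2$ independently of $\delta$ and $\varepsilon$. So $|q_\varepsilon^\delta|\leq C$ by Lemma \ref{lem_copy}(1).

Now replace $h$ by $h_1$, and $g_R$ by a metric $g_1=e+O(|y|^2)$ from a bounded set. By locality, $g_1$ may be cut off so that it equals $g_R$ outside $2rQ$. Applying Lemma \ref{lem_copy}(1) to both terms of the numerator, we see that the quotient changes by at most
\begin{equation}\label{eq_stability}
C\Big(\varepsilon^{-1}\sup_{2rQ}|g_1-g_R|+|h_1-h|\Big).
\end{equation}
In particular, $q_\varepsilon^\delta$ is Lipschitz with constant $C\delta^{-2}$. Therefore there are reciprocals of integers $\varepsilon_i\to0$ such that, for every $\delta$ in a sequence tending to $0$, the functions $q_{\varepsilon_i}^\delta$ converge locally uniformly to a function $q^\delta$.

\emph{Step 2.} Let $g$ be a metric, and let $h$ be supported in a coordinate ball $U$ on which an orthonormal frame field is fixed. We claim that, for fixed $\delta$ and $\varepsilon=\varepsilon_i\to0$,
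\begin{equation}\label{eq_quotient}
\Big|\frac{\mu(g+\varepsilon h)-\mu(g)}{\varepsilon}-\int_Uq^\delta(R,h)\,d\vol\Big|\leq C\delta\vol(U)+o(1).
\end{equation}
Here $C$ depends on $h$ only through $\|h\|_{C^0}$.

Choose points $x_l\in U$ such that the cubes $rQ$ in the normal coordinates at the $x_l$ are disjoint and fill $U$ up to a set of volume $o(1)$. This is possible with a grid on each of many small pieces of $U$, on which the frame is almost constant. Let $h^\flat$ be equal to $\psi_\delta(y/r)h(x_l)$ on the $l$-th cube and zero elsewhere.

On that cube, $g-g_{R(x_l)}=O(r^3)$, and $r^3/\varepsilon\to0$. By locality and \eqref{eq_stability},
\begin{displaymath}
\frac{\mu(g+\varepsilon h^\flat)-\mu(g)}{\varepsilon}=\sum_lr^nq_\varepsilon^\delta\big(R(x_l),h(x_l)\big)+o(1)=\int_Uq^\delta(R,h)\,d\vol+o(1).
\end{displaymath}
Next we compare $g+\varepsilon h^\flat$ with $g+\varepsilon h$ by Lemma \ref{lem_copy}(2), used with the radius $C\sqrt\varepsilon=C\delta r$. The integrand is $O(\varepsilon r)$ on the cubes shrunk by a factor $1-C\delta$. It is $O(\varepsilon)$ on a further set of volume at most $C\delta\vol(U)+o(1)$, and zero elsewhere. This proves \eqref{eq_quotient}.

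\emph{Step 3.} Let $U$ be a very small ball around a point with prescribed curvature, and let $h$ have prescribed constant components on almost all of $U$. Then \eqref{eq_quotient} gives $|q^\delta-q^{\delta'}|\leq C(\delta+\delta')$ on bounded sets. Hence $q^\delta$ converges locally uniformly to a continuous function $q$.

The estimate \eqref{eq_quotient} is uniform along the segment $g+th$, $0\leq t\leq1$. We apply it for $t=0,\varepsilon_i,2\varepsilon_i,\ldots$ and sum. Letting first $i\to\infty$ and then $\delta\to0$, we obtain \eqref{eq_derivative} with $q(R,h)$ in place of $\langle E(R),h\rangle$.

Applying this formula to small multiples of $h$, we see that the derivative of $\mu$ at $g$ in the direction $h$ exists and equals $\int q(R,h)\,d\vol$. Since it is continuous in $g$, it is additive in $h$. It also does not depend on the frame field. Localizing as above, we find that $q$ is linear in $h$ and $\mathrm O(n)$-invariant.
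\endproof

\proof[Proof of Proposition \ref{prop_closed}]
Let $g_i\to g$ boundedly. By \eqref{eq_derivative},
\begin{displaymath}
\mu(g_i+th)-\mu(g_i)=t\int\langle E(R_{g_i}),h\rangle\,d\vol_{g_i}+o(t)
\end{displaymath}
uniformly in $i$. For fixed $t$, the left hand side tends to $\mu(g+th)-\mu(g)$. Thus the components of $E$ are weakly continuous, and $E$ is a polynomial by Proposition \ref{prop_null}.

If $\varphi_t$ is the flow of a vector field $X$, then $\varphi_t^*g=g+t\mathcal L_Xg+O(t^2)$. Isometry invariance and the Lipschitz property give $\int\langle E,\mathcal L_Xg\rangle\,d\vol=0$ for $X$ supported in a coordinate ball. So $E$ is divergence free.

By Proposition \ref{prop_lovelock}, $E=\sum c_kE_k$. Then $\mu-\sum c_kV_k$ does not change under perturbations supported in a coordinate ball. By a partition of unity, any two metrics are connected by finitely many such perturbations.
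\endproof

\proof[Proof of Theorem \ref{thm_hadwiger}]
The $V_k$ are Lipschitz by Proposition \ref{prop_variation}, applied along the segment from $g$ to $g'$. They are linearly independent, as Euclidean balls show.

Conversely, let $\mu$ be a Lipschitz Riemannian valuation. We subtract the combination given by Proposition \ref{prop_closed}. By locality, we may then assume that $\mu(P,g)$ does not change under perturbations with compact support in the interior of $P$.

We claim that $\mu(P,g)$ depends only on $P$ and on the induced metric $\bar g$ of $\partial P$. Suppose that $\bar g=\bar g'$. After a diffeomorphism which fixes the boundary, the unit normals agree too, so that $h=g'-g$ vanishes along $\partial P$. Let $u\geq0$ be a defining function of $\partial P$, let $\psi$ be a cutoff function equal to $1$ near $0$, and put $g_l=g+\frac lmh$ for $0\leq l\leq m$. The tensor $\frac1m\psi(mu)h$ is bounded in $C^2$ and has $C^0$-norm $O(m^{-2})$. Since $g_{l+1}$ and $g_l+\frac1m\psi(mu)h$ agree near the boundary,
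\begin{displaymath}
|\mu(g_{l+1})-\mu(g_l)|=\big|\mu\big(g_l+\tfrac1m\psi(mu)h\big)-\mu(g_l)\big|\leq Cm^{-2}.
\end{displaymath}
Summing over $l$ and letting $m\to\infty$ proves the claim.

For a closed $(n-1)$-manifold $N$ put $\nu(N,\bar g):=\frac12\mu(N\times[0,1],\bar g+dt^2)$. This function is local and Lipschitz. A change of the boundary metric can be carried out within a collar. By the claim and by locality, its effect on $\mu$ is the same in $P$ as at either end of $\partial P\times[0,1]$. Hence
\begin{displaymath}
\mu(P,g)-\mu(P,g')=\nu(\partial P,\bar g)-\nu(\partial P,\bar g').
\end{displaymath}
We apply Proposition \ref{prop_closed} to $\nu$ and recall that $V_k(\partial P)=2V_k(P)$ for odd $n-k$. After subtracting a combination of these $V_k$, we may assume that $\mu$ is a diffeomorphism invariant. After subtracting a multiple of $V_0=\chi$, it also vanishes on the disc $D^n$.

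Finally, let $P'$ be obtained from $P$ by attaching a $k$-handle. Rounding corners as at the beginning of this section, we get from \eqref{eq_val} that
\begin{displaymath}
\mu(P')=\mu(P)+\mu(D^n)-\mu(S^{k-1}\times D^{n-k+1}),
\end{displaymath}
where $S^{-1}=\emptyset$. Since $S^k\times D^{n-k}$ arises from $D^n$ by attaching a $k$-handle, induction on $k$ shows that $\mu$ vanishes on all these products. Every compact manifold has a handle decomposition, so $\mu=0$.
\endproof

\section{Continuity of the Riemannian curvature measures}\label{sec_continuity}

In this section we prove $(1)\Rightarrow(2)$ in Theorem \ref{thm_schneider}. We begin with an estimate in Euclidean space. The choice of the test function in its proof follows Serre \cite{serre}.

\begin{Proposition}\label{prop_flat}
Let $\Omega\subset\R^d$ be open and $K\subset\Omega$ compact. Let $h$ and $v$ be smooth on $\Omega$ with $|h|\leq1$ and $|dv|\leq1$, and suppose that $T:=L(h)\geq0$ and $Y:=D^2v\geq0$. If $T_l$ and $B_l$ are continuous fields with values in $\A^2$ and $\A^1$ such that $-T\leq T_l\leq T$ and $-Y\leq B_l\leq Y$, then
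\begin{displaymath}
\int_K|T_1\cdots T_j\,B_1\cdots B_b|\leq C(K,\Omega).
\end{displaymath}
\end{Proposition}

\proof
We first reduce to $b=0$. Add $b$ variables $t_1,\ldots,t_b\in(-2,2)$, and replace $h$ by $h+dv'\otimes dv'$, where $v'=v+\frac12|t|^2$. By \eqref{eq_curv} this replaces $T$ by $T+\frac12(Y+\sum_l\widehat{dt_l})^2$, which dominates $\pm T_l$ and $\pm B_l\widehat{dt_l}$. The product of all these curvature tensors has the same norm as the given product.

So let $b=0$ and $2\leq m:=2j\leq d$. The operator $L$ commutes with restriction to affine subspaces. By \eqref{eq_norm}, Fubini's theorem and a covering by small balls, we may assume that $d=m$ and that $K$ and $\Omega$ are the balls $\mathbb B_1$ and $\mathbb B_3$ of radii $1$ and $3$.

For a positive definite form $H$ let $\sigma_H$ be the trace of $T$ with respect to $H$, and put
\begin{displaymath}
\kappa:=\inf_H\ \sigma_H^{\,j}\det H .
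\end{displaymath}
This is an upper semicontinuous function on $\Omega$. Since $T\geq0$, the values of $T_l$ on $H$-orthonormal pairs are bounded by $\sigma_H$. Hence all components of $T_l$ in an $H$-orthonormal basis are bounded by $C\sigma_H$. It follows that $|T_1\cdots T_j|\leq C\kappa$.

Let $f>0$ be smooth on $\overline{\mathbb B}_2$. By \cite{cns} there is a smooth convex $u$ on $\overline{\mathbb B}_2$ with $\det D^2u=f$ and zero boundary values. Alexandrov's estimate \cite{gutierrez} gives $\|u\|_{C^0}^m\leq C\int f$. For $H=D^2u$ we have
\begin{displaymath}
\frac{T\,H^{m-2}}{(m-2)!}=\sigma_H\det H\geq\kappa^{1/j}f^{1-1/j}.
\end{displaymath}
Let $\psi\geq0$ be supported in $\mathbb B_{3/2}$ and equal to $1$ on $\mathbb B_1$. We use the first formula in \eqref{eq_parts} once, and then the second one $m-2$ times with growing cutoff functions. This gives
\begin{displaymath}
\int\psi\,T\,H^{m-2}\leq C\int_{\mathbb B_{3/2}}e^2H^{m-2}\leq C\|u\|_{C^0}^{m-2}.
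\end{displaymath}
Therefore
\begin{displaymath}
\int_{\mathbb B_1}\kappa^{1/j}f^{1-1/j}\leq C\Big(\int_{\mathbb B_2}f\Big)^{1-1/j}.
\end{displaymath}
Letting $f$ tend to $\kappa\,1_{\mathbb B_1}$ in $L^1$ yields $\int_{\mathbb B_1}\kappa\leq C$.
\endproof

For the rest of the section, let $(M_i,P_i)\to(M,P)$ with curvature bounded below. After rescaling, the lower bound is $-1$. We fix $x_0\in M$ and normal coordinates $y$ at $x_0$, adapted to $\partial P$ if $x_0\in\partial P$. Constants, including those in $\prec$, may depend on $(M,P,x_0)$. They do not depend on $i$ or on the parameters $s$ and $r$ below, unless this is indicated.

The following charts are a variant of the distance coordinates of Perelman \cite{perelman}; compare also \cite{lebedeva_petrunin}.

\begin{Lemma}\label{lem_chart}
For every small $s>0$ there is $r_0>0$ with the following property. For large $i$ there are charts of $M_i$ with image $\mathbb B_{r_0}$ which converge to $y$, and smooth functions $w_i$ on $\mathbb B_{r_0}$, such that:
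\begin{enumerate}
\item $g_i\to g$ uniformly.
\item $W_i:=D^2w_i\geq s\,e$ and $\Gamma_i^a\prec W_i$ for all $a$.
\item $\limsup_i\sup_{\mathbb B_r}|dw_i|\leq Csr$ for $r\leq r_0$.
\item If $x_0\in\partial P$, then $P_i=\{y^n+\rho_i(y')\leq0\}$ near $0$, and $\rho_i\to\rho$ in $C^1$. Otherwise a fixed neighborhood of $0$ lies in $P_i$ or misses $P_i$, according to whether it lies in $P$ or misses $P$.
\end{enumerate}
\end{Lemma}

\proof
Let $f_a^\pm$ be $\frac1{2s}$ times the squared distance from the point with coordinates $\mp se_a$, and put $\lambda=s^{-1}+s$. Near $x_0$ these $2n$ functions are smooth, with $df_a^\pm(x_0)=\pm dy^a$ and $\Hess f_a^\pm=\lambda g+O(s)$. By Hessian comparison and the smoothing of Greene and Wu \cite{greene_wu}, they are uniform limits of smooth, uniformly Lipschitz functions $f_{a,i}^\pm$ on balls of radius $s/2$ in $M_i$ with
\begin{displaymath}
S_{a,i}^\pm:=\lambda g_i-\Hess f_{a,i}^\pm\geq0 .
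\end{displaymath}

Let $x_i\to x$, with $x$ near $x_0$,, let $v$ be a unit vector at $x$, and let $\tau>0$ be small. Consider unit speed geodesics in $M_i$ from $x_i$ to points which converge to $\exp_x(\tau v)$, with lengths tending to $\tau$. For each of the $2n$ functions $f$, the upper bound on the Hessian shows that the initial vectors $v_i$ satisfy
\begin{equation}\label{eq_onesided}
df_i(v_i)\geq df(v)-C_s\tau-o(1).
\end{equation}
We apply this to minimizing geodesics, both for $v$ and for $-v$. By Toponogov's theorem the angle between the two initial vectors tends to $\pi$. So \eqref{eq_onesided} becomes a two-sided estimate. Letting $\tau\to0$ slowly, we obtain unit vectors $v_i$ with $df_i(v_i)\to df(v)$ for all $2n$ functions.

Put $F_i=(f_{a,i}^+)_a$ and $F=(f_a^+)_a$. It follows that $F_i$ is a local diffeomorphism on a fixed neighborhood. Moreover, in terms of $F_i$, the metrics and the differentials $df_{a,i}^\pm$ converge uniformly. Since $F_i$ is uniformly close to the chart $F$, it is a covering over a small ball. Two points with the same image are joined by a path of length $o(1)$, so there is only one sheet. Write $y=G(F)$, and use $G(F_i)$ as the chart of $M_i$. Then (1) holds, and $f_{a,i}^\pm\to f_a^\pm$ in $C^1$.

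By the chain rule,
\begin{displaymath}
\Gamma_i^c=\sum_a\partial_aG^c\,S_{a,i}^+-Z_i^c,\qquad Z_i^c:=\lambda\sum_a\partial_aG^c\,g_i+\sum_{a,b}\partial_a\partial_bG^c\,df_{a,i}^+\otimes df_{b,i}^+ .
\end{displaymath}
The $Z_i^c$ converge uniformly. Their limit is $O(s)$ at the origin, where the Christoffel symbols of $g$ vanish and $\partial_aG^c=\delta_a^c$. Thus, for small $r_0$ and large $i$, we have $\Gamma_i^c\prec S_i+se$, where $S_i:=\sum_{a,\pm}S_{a,i}^\pm$.

Put $\varphi_i=\sum_{a,\pm}f_{a,i}^\pm$ and $w_i=-\varphi_i+(n\lambda+s)|y|^2$. Then
\begin{displaymath}
W_i=S_i+2se+2n\lambda(e-g_i)-\sum_c\partial_c\varphi_i\,\Gamma_i^c .
\end{displaymath}
The limits of $d\varphi_i$ and of $e-g_i$ vanish at the origin. So after shrinking $r_0$ we have $W_i\geq\frac12S_i+se$ for large $i$, which gives (2). The $w_i$ converge in $C^1$ to a smooth function $w$ with $dw(0)=0$ and $D^2w(0)=O(s)$, which gives (3).

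For (4), let $x_i\in\partial P_i$ converge to $x\in P$, and suppose that the outer unit normals converge in the chart to $\nu$. Let $v$ point into the interior of $P$. Since $\II\geq0$, shortest paths in $P_i$ are geodesics of $M_i$. Since inner distances converge, \eqref{eq_onesided} applies to the shortest paths in $P_i$ from $x_i$ to points which converge to $\exp_x(\tau v)$.

The covectors $df_a^\pm$ are close to $\pm dy^a$, so \eqref{eq_onesided} forces $|v_i-v|\leq C_s\tau+o(1)$. The vectors $v_i$ do not point out of $P_i$. Letting $\tau\to0$ gives $\langle\nu,v\rangle\leq0$. Hence $x\in\partial P$, and $\nu$ is the outer normal of $P$ at $x$.

Thus $\partial P_i$ stays away from compact subsets of the interior of $P$, and its normals converge uniformly. Near a point of $\partial P$, each line in the direction $y^n$ therefore starts inside $P_i$, ends outside, and can cross $\partial P_i$ only outwards. This proves (4).
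\endproof

\begin{Proposition}\label{prop_continuity}
The measures $\Phi_j(P_i,\cdot)$ and $\Phi_{j,b}(P_i,\cdot)$ converge weakly to $\Phi_j(P,\cdot)$ and $\Phi_{j,b}(P,\cdot)$.
\end{Proposition}

\proof
We use the notation $d,N,\sigma$ of Section \ref{sec_weak}. Let $\Psi_i$ be $\Phi_j(M_i,\cdot)$ in the interior case and $\Phi_{j,b}(P_i,\cdot)$ in the boundary case, and let $\Psi$ be the corresponding measure on $N$. Fix $x_0\in N$ and a small $s$. Let $r\leq s$ be much smaller than $r_0$, and let $i$ be large. We mostly omit the index $i$.

\emph{Step 1.} We claim that on $\mathbb B_{3r}\subset\R^d$ there are $h$, $\rho$ and $v$ with $|h|\leq Cr^2$ and $|d\rho|,|dv|\leq Cr$, such that $A:=D^2\rho$ and $Y:=D^2v$ satisfy
\begin{equation}\label{eq_structure}
e\prec Y,\qquad \II\prec Y,\qquad \II-A\prec sY,\qquad R-L(h)\prec sY^2 .
\end{equation}
Moreover, $h$ and $\rho$ converge uniformly as $i\to\infty$.

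In the interior case we take $\II=0$, $\rho=0$, $h=g_i-e$ and $v=w/s$. The claim then follows from Lemma \ref{lem_chart} and \eqref{eq_curv}.

In the boundary case all forms are pulled back by $\iota(y')=(y',-\rho(y'))$. Put $U=\iota^*W\geq se$. With $c=|d(y^n+\rho)|_{g_i}=1+O(r^2)$, we have
\begin{displaymath}
c\,\II=\iota^*\Hess(y^n+\rho)=A-\iota^*\Big(\Gamma^n+\sum_{a<n}\partial_a\rho\,\Gamma^a\Big),
\end{displaymath}
so that $c\,\II-A\prec U$. Let $v=2\rho+s^{-1}w\circ\iota$. Since $|\partial_nw|\leq Csr\leq s$ and $\II\geq0$,
\begin{displaymath}
Y=(2-s^{-1}\partial_nw)A+s^{-1}U\geq c\,\II-CU+s^{-1}U\geq\tfrac12\II+\tfrac1{2s}U .
\end{displaymath}
This gives the first three relations in \eqref{eq_structure}, and also $U\prec sY$.

The Christoffel symbols of the induced metric $\bar g$ are $\bar\Gamma^a=\iota^*\Gamma^a+dy^a(\nu)\,\II$, and $dy^a(\nu)=O(r)$ for $a<n$. Hence $\bar\Gamma^a\prec sY$. Put $h=\bar g-e-d\rho\otimes d\rho$. The Gauss equation and \eqref{eq_curv} give
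\begin{displaymath}
R-L(h)=\tfrac12(A^2-\II^2)-\tfrac12\sum\bar g_{ab}\bar\Gamma^a\bar\Gamma^b\prec sY^2 ,
\end{displaymath}
as claimed.

\emph{Step 2.} Since $R\geq-\frac12g_i^2\geq-CY^2$, there is a constant $C_1$ such that
\begin{displaymath}
T:=L(h+C_1\,dv\otimes dv)=L(h)+\tfrac12C_1Y^2\geq Y^2 .
\end{displaymath}
Then $R$, $L(h)$ and $s^{-1}(R-L(h))$ are $\prec T$, while $\II$, $A$ and $s^{-1}(\II-A)$ are $\prec Y$. We rescale $\mathbb B_{3r}$ to $\mathbb B_3$ and divide the potentials by $r^2$. Proposition \ref{prop_flat} shows that every product of these six forms has $L^1$-norm at most $Cr^d$ on $\mathbb B_r$. In particular,
\begin{equation}\label{eq_L1}
|\Psi_i|(\mathbb B_r)\leq Cr^d,\qquad \int_{\mathbb B_r}\big|R^j\II^b-L(h)^jA^b\big|\leq Csr^d .
\end{equation}

\emph{Step 3.} Fix a smooth function $\psi$ with compact support in $\mathbb B_1$ and put $\psi_r=\psi(\cdot/r)$. The metric differs from $e$ by $O(r^2)$. So by \eqref{eq_gram} and \eqref{eq_L1},
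\begin{displaymath}
\int\psi_r\,d\Psi_i=\int\psi_r\,\frac{L(h_i)^jA_i^b\,e^{d-2j-b}}{(d-2j-b)!}+O(sr^d).
\end{displaymath}
The same formula holds for $\Psi$ and the smooth limits of $h_i$ and $\rho_i$.

As in \cite{bedford_taylor}, we replace the factors $L(h_i)$ and $A_i$ by their limits one at a time. By \eqref{eq_parts}, each replacement changes the integral by at most the $C^0$-distance of the potentials, times $C_r$, times the $L^1$-norm of the product of the other factors. These $L^1$-norms are bounded by Step 2. Hence
\begin{equation}\label{eq_density}
\limsup_i\Big|\int\psi_r\,d\Psi_i-\int\psi_r\,d\Psi\Big|\leq Csr^d .
\end{equation}

\emph{Step 4.} By \eqref{eq_L1}, Lemma \ref{lem_chart}(4) and compactness, the total variations of the $\Psi_i$ are bounded. Pass to a subsequence along which $\Psi_i\to\Psi_\infty$ and $|\Psi_i|\to\mathfrak m$ weakly. The measure $\mathfrak m$ is concentrated on $N$ and has finite upper $d$-dimensional density at every point. So it is absolutely continuous with respect to $\sigma$, and so is $\Psi_\infty-\Psi$. Since $s$ is arbitrary, \eqref{eq_density} shows that the density of $\Psi_\infty-\Psi$ vanishes at its Lebesgue points. Thus $\Psi_i\to\Psi$.

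In the interior case we also have $\mathfrak m(\partial P)=0$. By Lemma \ref{lem_chart}(4), the restrictions of $\Psi_i$ to $P_i$ therefore converge to the restriction of $\Psi$ to $P$.
\endproof

\section{Natural measures}\label{sec_measures}

Let $\Phi$ be a natural measure which is weakly continuous under bounded convergence. We keep the notation of Section \ref{sec_weak}. In the interior case we consider only pairs with $P=M$. In the boundary case we assume that $\Phi(P,\cdot)$ is always concentrated on $\partial P$.

\begin{Proposition}\label{prop_density}
There is a continuous $\mathrm O(d)$-invariant function $f$ on $\J$ such that $\Phi=f(J)\,\sigma$ on the set of all points of $N$ whose jet belongs to $\J$.
\end{Proposition}

\proof
\emph{Step 1. Transplanting.} Fix $J\in\J$ and a pair $(M,P)$ with jet $J$ at a point $x\in N$. Extend the frame at $x$ to a smooth frame field. Let $(M_i,P_i)$ be pairs whose jets at points $x_i$ converge to $J$, and let $g_i,\rho_i$ be their data in normal coordinates at $x_i$. Let $r_i>0$ tend to zero so fast that the second derivatives of $g_i$ and $\rho_i$ oscillate by $o(1)$ on $2r_iQ$, where $Q=(-\frac12,\frac12)^n$.

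Fix a small $\delta>0$, and then $\eta>0$ much smaller than $\delta^2$. Choose a grid of points $z\in N\cap B(x,\eta)$ such that the cubes $(1+\delta)r_iQ$ in the normal coordinates at these points are disjoint, while the cubes $r_iQ$ cover $N\cap B(x,\eta)$ up to a proportion $O(\delta)$. Let $g_z,\rho_z$ be the data of $(M,P)$ in these coordinates. On each cube replace them by
\begin{displaymath}
g_z+\psi\cdot(g_i-g_z),\qquad \rho_z+\psi(\cdot,0)\,(\rho_i-\rho_z).
\end{displaymath}
Here $\psi$ is supported in $(1+\delta)r_iQ$, equals $1$ on $r_iQ$, and satisfies $|D^l\psi|\leq C(\delta r_i)^{-l}$.

The differences $g_i-g_z$ and $\rho_i-\rho_z$ vanish to first order at the origin, and their second derivatives are $O(\eta)+o(1)$. So the change tends to zero in $C^1$, and its $C^2$-norm is $O(\eta\delta^{-2})+o(1)$. In particular, $\II$ stays positive there.

We obtain pairs $(\tilde M_i,\tilde P_i)$ which converge boundedly to $(M,P)$. Each of them contains at least $c_\eta r_i^{-d}$ disjoint isometric copies of the cube $r_iQ$ around $x_i$. Their jets on $B(x,\eta)$ lie in any given neighborhood of $J$, if $\eta$ is small enough.

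\emph{Step 2. The density is bounded.} We claim that there are a neighborhood $\mathcal U$ of $J$ and a constant $C$ with the following property: in every pair, and at every point with jet in $\mathcal U$, the upper $d$-dimensional density of $|\Phi|$ is at most $C$.

If not, we can choose the data in Step 1 so that $|\Phi|(P_i,r_iQ)\geq i\,r_i^d$. By naturality, the total variation of $\Phi(\tilde P_i,\cdot)$ is then at least $c_\eta i$. These measures converge weakly, which contradicts the Banach--Steinhaus theorem.

It follows that $\Phi$ has a density with respect to $\sigma$, bounded by a fixed constant, on the open set where the jet lies in $\mathcal U$.

\emph{Step 3. The density depends only on the jet.} Suppose that each $x_i$ in Step 1 is a Lebesgue point of this density, with value $a_i$. Choose $r_i$ so small that the average of the density over $N_i\cap r_iQ$ is $a_i+o(1)$. Let $\phi\geq0$ be a continuous function supported in $B(x,\eta)$, bounded by $1$ and equal to $1$ on $B(x,\eta/2)$. By naturality on the copies, and by Step 2 on the rest of $B(x,\eta)$,
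\begin{displaymath}
\int\phi\,d\Phi(\tilde P_i,\cdot)=\big(a_i+O(\delta)+o(1)\big)\int\phi\,d\sigma .
\end{displaymath}
The left hand side converges. Hence $\limsup a_i-\liminf a_i\leq C\delta$, and since $\delta$ is arbitrary, the sequence $(a_i)$ converges.

Such sequences exist, since we may take Lebesgue points near $x$. Any two of them can be interlaced, so the limit $f(J)$ depends only on $J$. A diagonal argument shows that $f$ is continuous. Constant sequences show that the density equals $f(J)$ at every Lebesgue point. As the density does not depend on the frame, $f$ is $\mathrm O(d)$-invariant.
\endproof

\proof[Proof of Theorem \ref{thm_schneider}]
The implication $(1)\Rightarrow(2)$ is Proposition \ref{prop_continuity}, and $(2)\Rightarrow(3)$ is clear.

Assume (3). By Propositions \ref{prop_density} and \ref{prop_null}, $\Phi$ equals a combination $\sum c_j\Phi_j$ on all pairs with $P=M$. By naturality the same is true in the interior of every $P$. The difference $\Phi-\sum c_j\Phi_j$ is concentrated on the boundary, and it satisfies (3) by Proposition \ref{prop_continuity}.

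By the boundary case of the same two propositions, this difference equals a combination $\sum c_{j,b}\Phi_{j,b}$ on all pairs with $\II>0$. Every pair is a smooth limit of such pairs: replace $g$ by $e^{2tu}g$ with $\partial_\nu u>0$ on $\partial P$, and let $t\downarrow0$. This proves (1).

The densities of the $\Phi_j$, and those of the $\Phi_{j,b}$, are nonzero polynomials of distinct bidegrees, and every jet occurs. So these measures are linearly independent. Their number is $\sum_{k=0}^n(\lfloor k/2\rfloor+1)=\lfloor(n+2)^2/4\rfloor$.
\endproof

\subsection*{Examples}

\begin{enumerate}
\item \textbf{The total mean curvature.} The Riemannian valuation $\Phi_{0,1}(P)=\int_{\partial P}\tr\II$ is Lipschitz with respect to the $C^1$-norm. By interpolation it is $\frac12$-H\"older with respect to the $C^0$-norm on bounded sets. It agrees with $2\pi V_{n-2}$ on Euclidean balls, but not on a round sphere. So it is not a combination of intrinsic volumes, and the Lipschitz condition in Theorem \ref{thm_hadwiger} cannot be replaced by H\"older continuity with exponent $\frac12$.

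\item \textbf{The sectional curvature valuation.} Let $n\geq3$, and let $\omega_{n-2}$ be the volume of the unit ball in $\R^{n-2}$. Integrating the form of \cite[Section 5]{bernig_voide} along the outer normal segments of a smooth domain gives
\begin{displaymath}
\mu^{\mathrm{sec}}(P)=\frac{\Phi_{1,n-3}(P)}{(n-2)!\,\omega_{n-2}} .
\end{displaymath}
By Theorem \ref{thm_schneider}, $\mu^{\mathrm{sec}}$ is continuous under convergence with curvature bounded below. Up to a factor, $\Phi_{1,n-3}$ is the only continuous natural measure which is invariant under rescaling the metric and whose density is linear in $R$. The valuation $\mu^{\mathrm{sec}}$ vanishes on Euclidean domains but not on small spherical balls. By Theorem \ref{thm_hadwiger} it is therefore not Lipschitz.

\item \textbf{The octonionic projective plane.} For $n=16$ the space in Theorem \ref{thm_schneider} has dimension $81$. On $\mathbb OP^2$ its elements are $\mathrm F_4$-invariant. By \cite{bernig_voide}, $\mu^{\mathrm{sec}}$ induces the valuation $4V_2-3\tau_{\mathrm{oct}}$ on each tangent space, where $\tau_{\mathrm{oct}}$ is Alesker's octonionic pseudo-volume. Thus $\tau_{\mathrm{oct}}$ is induced by $\frac13(4V_2-\mu^{\mathrm{sec}})$, a valuation which is defined on all Riemannian $16$-manifolds and is continuous in the sense of Theorem \ref{thm_schneider}.
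\end{enumerate}

\end{document}
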